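\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\st}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\sect}[1]{\bigskip\bigskip\textbf{#1}\bigskip\par}
\newcommand{\fin}{~~$\blacksquare$}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\begin{center}
\textbf{Folding words, avoidability index}

\textbf{and undecidability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent ABSTRACT. A pattern is $k$-avoidable if some infinite word on $k$ letters contains no image of it under a nonerasing morphism. Its index is the least such $k$.

We prove that every integer $k\geq 2$ is the index of a pattern, and that $k$-avoidability is undecidable for every $k\geq 2$. Both results come from one construction: from a set of Wang tiles, we compute a pattern which has index $k$ if the tiles can tile the plane, and index $k+1$ otherwise.

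\bigskip\bigskip

A \emph{pattern} is a finite nonempty word on an alphabet of variables. An infinite word \emph{encounters} a pattern if one of its factors is obtained by substituting nonempty words for the variables, and \emph{avoids} it otherwise. By the theorems of Thue, $xxx$ has index $2$ and $xx$ has index $3$. Bean, Ehrenfeucht and McNulty [2] and Zimin [10] showed how to decide whether a pattern can be avoided on some finite alphabet. Baker, McNulty and Taylor [1] found a pattern of index $4$, which is avoided by a four-letter form of the paperfolding sequence. Clark [5] found a pattern of index $5$.

Two questions have been central in this subject (see [1], [4] and [6]). The first one asks whether the index of avoidable patterns is bounded; we know of no earlier example with index $6$ or more. The second one asks whether there is an algorithm which decides if a given pattern is $k$-avoidable. We give a negative answer to both. Every $k\geq 2$ is an index, and no algorithm exists for any fixed $k\geq 2$, even for $k=2$.

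The method shares the use of derivation with the study of paperfolding sequences and curves by Oger [8]. There, the objects are characterized by being indefinitely derivable, a long factor determines its position modulo a high power of $2$, and the recurrence of factors is used to extend finite configurations. Oger notes that his sequences are defined by countably many rules rather than by one. We consider words with a similar derivation in a larger base. We show that one forbidden pattern can impose this derivation at all scales, and that the successive derivatives can be made to carry larger and larger parts of a tiling.

Some other ideas are borrowed. Cutting a pattern into independent fragments is Cassaigne's device of formulas (see [4]). In a free monoid, a disjunction of equations can be replaced by a single equation (see [7]). Section 1 gives a substitute for that result in which all the words must be factors of a given infinite word. Forcing a hierarchy in order to prove undecidability goes back to Berger [3] and Robinson [9]. We use Berger's theorem in the following form: no algorithm decides whether a finite set of Wang tiles can tile $\Z^2$.

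\sect{1. Systems of equations and patterns.}

In this section, we show that one pattern can play the role of a disjunction of systems of word equations. One implication holds in all recurrent words, and the other one in a class of words which we call rigid.

Alphabets are finite, and positions in infinite words are numbered from $0$. An infinite word is \emph{recurrent} if each of its factors occurs infinitely often. For each infinite word $W$, there exists a recurrent word whose factors are all factors of $W$: take any point of a minimal subshift contained in the orbit closure of $W$. So a $k$-avoidable pattern is avoided by a recurrent word on $k$ letters.

\st{Definitions.} A \emph{system} is a finite nonempty set of \emph{equations} $p\doteq q$, where $p,q$ are nonempty words in some variables. An infinite word $W$ \emph{solves} the system if nonempty words can be assigned to the variables so that the two sides of each equation become the same word, and this word is a factor of $W$. In particular, $p\doteq p$ just requires $p$ to become a factor. Once an assignment is fixed, we use the same symbol for a word in the variables and for its value.

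\st{Definition.} For an integer $C\geq 1$, an infinite word is \emph{$C$-rigid} if:

\noindent (R1) no factor $z$ with $|z|\geq C$ has a period $\leq |z|/2$;

\noindent (R2) for any nonempty words $x,y$, if $uxv$ and $uyv$ are factors and if $|u|,|v|\geq C\max(|x|,|y|)$, then $x=y$.

\medskip A $C$-rigid word is $C'$-rigid for each $C'\geq C$.

\st{Theorem 1.1.} From an integer $C\geq 1$ and systems $S_1,\dots,S_m$ with $m\geq 1$, one can compute a pattern $\Pi$ such that:

\noindent 1) each recurrent word which solves one of the $S_i$ encounters $\Pi$;

\noindent 2) each $C$-rigid word which encounters $\Pi$ solves one of the $S_i$.

\st{Lemma 1.1.1.} The Theorem is true for $m=1$.

\st{Proof of the Lemma.} For each equation $p\doteq q$, we take $4C$ new variables and we write
\[
U=pB_1qB_2\cdots pB_{2C-1}qB_{2C},\qquad V=B'_1pB'_2q\cdots B'_{2C-1}pB'_{2C}q.
\]
Let $\Pi$ be the product of all the words $UpV$ and $UqV$, separated by further new variables.

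Suppose that a recurrent word solves the system, and let $w$ be the common value of $p$ and $q$. There is a factor $wu_1wu_2\cdots u_{4C}w$ with all the $u_i$ nonempty. Assigning the $u_i$ to the new variables makes both $UpV$ and $UqV$ equal to this factor. Recurrence then provides values for the separating variables.

If a $C$-rigid word encounters $\Pi$, then $UpV$ and $UqV$ become factors, with $|U|,|V|\geq C\max(|p|,|q|)$. So we have $p=q$ by (R2).\fin

\st{Lemma 1.1.2.} From $C$ and two systems $S,S'$, one can compute a system $S''$ such that each recurrent word which solves $S$ or $S'$ solves $S''$, and each $C$-rigid word which solves $S''$ solves $S$ or $S'$.

\st{Proof of the Lemma.} We write the sides of the equations of $S$ one after the other, and we replace the successive occurrences of variables by distinct variables $y_1,\dots,y_n$. A \emph{test} of $S$ is a pair $(p,q)$ which consists either of the two sides of an equation after this replacement, or of two variables $y_i,y_j$ which replace the same variable. Both members of a test are factors of $y_1\cdots y_n$. We do the same for $S'$ with other variables.

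Write $A=A_1\cdots A_C$, where the $A_i$ are new variables. For each test $(p,q)$ of $S$ or $S'$, we take new variables $U,V,T_1,T_2$ and we put in $S''$ the equation
\begin{equation}
AUpVT_2\doteq T_1UqVA.
\end{equation}
We call $T_1,T_2$ \emph{flags} of the system to which the test belongs. For each flag $T$ of $S$ and each flag $T'$ of $S'$, we take new variables $P,P_1,P_2,Q,Q_1$ and we put in $S''$ the equations
\begin{equation}
PT\doteq P_1A,\quad PT'\doteq P_2A,\quad P_1T'\doteq P_2T,\quad PTQ\doteq PAQ_1.
\end{equation}

First suppose that a recurrent word $W$ solves one of the two systems. We give to $A$ a value $a$ which is a factor of length $C$.

For the system which is solved, we give to each $y_i$ the value of the variable that it replaces. The members of a test then have a common value $w$. We choose nonempty $U,V$ such that $aUwVa$ is a factor, and we take $T_1=T_2=a$. Then (1) holds.

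For the other system, we choose nonempty $u,v$ such that $auva$ is a factor. We mark each position of $W$ where $v$ begins in an occurrence of $auva$. Infinitely many positions are marked. We give to the variables $y_i$ of that system the successive factors between marked positions. For each test $(p,q)$, both $aupva$ and $auqva$ are then factors. Take an occurrence of the first one and a later, disjoint occurrence of the second one. The factor which spans them can be written both as $aupvT_2$ and as $T_1uqva$, where $T_1$ and $T_2$ begin and end with $a$. So (1) holds with $U=u$ and $V=v$.

Now consider (2). One of $T,T'$ is equal to $a$, and the other one, say $T^*$, is a factor which begins and ends with $a$. We choose a letter $P$ such that $PT^*$ is a factor, then a letter $Q$ such that $PTQ$ is a factor. We take $P_1=PTa^{-1}$, $P_2=PT'a^{-1}$ and $Q_1=a^{-1}TQ$. Both sides of the third equation are equal to $PT^*$, and the three other equations are clear. So $W$ solves $S''$.

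Conversely, suppose that a $C$-rigid word solves $S''$. If all the flags of one system are equal to $A$, then (1) gives $p=q$ for each of its tests, and these words are factors. So that system is solved. It remains to exclude the existence of flags $T\neq A$ of $S$ and $T'\neq A$ of $S'$.

For such flags, we compute in the free group on the alphabet. By (2), the elements $t=TA^{-1}=P^{-1}P_1$ and $t'=T'A^{-1}=P^{-1}P_2$ are nontrivial and commute. As $P$ and $P_1$ are prefixes of the same word, $t$ or $t^{-1}$ is a word. The same is true for $t'$. Two nonempty words which commute are powers of one word, so we have $t=\rho^{e}$ and $t'=\rho^{f}$ for a nonempty word $\rho$ and nonzero integers $e,f$.

By the last equation of (2), one of the words $A$ and $T=\rho^eA$ is a prefix of the other. For either sign of $e$, it follows that $A$ is a prefix of $\rho\rho\rho\cdots$. Moreover $\rho A$ is a factor: it is a suffix of $T$ if $e>0$, and of $PA$ if $e<0$. If $e<0$ or $f<0$, then $A$ begins with $\rho$, and we write $z=\rho A$. Otherwise, we write $z=\rho\rho A$, which is a suffix of $P_1T'=P\rho^{e+f}A$. In both cases, $z$ is a factor with period $|\rho|\leq |z|/2$, and $|z|\geq |A|\geq C$. This contradicts (R1).\fin

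\st{Proof of the Theorem.} We apply Lemma 1.1.2 $m-1$ times, then Lemma 1.1.1.\fin

\sect{2. Folding words: derivatives, synchronization, tilings.}

Here we associate an infinite word to each tiling of the plane. We show that its blocks can be recognized by equations, whatever their length. Then we give finitely many systems which these words do not solve, and such that any word which solves none of them produces a tiling.

We fix an integer $k\geq 2$ and a prime $D>12k$, and we write $r=4D^2+1$. To each \emph{digit} $t\in\{0,\dots,r-1\}$, we associate a \emph{value} $v_t\in(\Z/D\Z)^2$ as follows:
\[
v_t=(i,\,x+iu)\quad\text{for } t=uD^2+xD+i,\quad 0\leq u\leq 3,\quad 0\leq x,i<D,
\]
and $v_{r-1}=(0,0)$. The $D^2$ digits with a given $u$ form \emph{lap} $u$. Each lap contains each value exactly once.

Consider the free abelian group with a basis indexed by the nonzero values. Let $b_t$ be the basis vector indexed by $v_t$ if $v_t\neq(0,0)$, and let $b_t=0$ otherwise. In particular, $b_0=b_{r-1}=0$. We define $F$ by
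\[
F(0)=0,\qquad F(rm+t)=F(m)+b_t\quad(m\geq 0,\ 0\leq t<r).
\]
We denote by $g(n)$ the reduction of $F(n)$ modulo $D$, and by $G$ the finite group where $g$ takes its values. We also write $b_t$ for its image in $G$.

The differences $F(n+1)-F(n)$ behave like the turns of a paperfolding curve. They are periodic outside one residue class modulo $r$, and those in that class reproduce the whole sequence. So $g(n)$ plays the role of the direction of the $n$-th segment, and passing from $rm+t$ to $m$ plays the role of derivation.

\st{Lemma 2.1.} 1) $g(n)$ determines $n$ modulo $D$.

\noindent 2) The vectors $b_{t+1}-b_t$ for $0\leq t\leq r-2$ are distinct modulo $D$.

\noindent 3) For each $m$, $F(m+1)-F(m)$ is one of these vectors.

\noindent 4) If $\gamma\in G$ and $g(m+t)=\gamma+b_t$ for $t=0,1,2$, then $r$ divides $m$.

\st{Proof.} The linear form which sends the basis vector indexed by $(i,y)$ to $i$ sends $b_t$ to $t$ modulo $D$. So it sends $g(n)$ to the sum of the digits of $n$, which is congruent to $n$ since $r\equiv 1 \pmod D$. This proves 1).

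We have $v_t\neq v_{t+1}$, so $b_{t+1}-b_t$ modulo $D$ determines the pair $(v_t,v_{t+1})$. This pair gives $i$ and $x+iu$. It also gives $x+(i+1)u$ if $i<D-1$, and $x+1$ if $i=D-1$. In both cases it determines $x$ and $u$, whence 2).

For $m=rm'+t$, the difference $F(m+1)-F(m)$ is $b_{t+1}-b_t$ if $t\leq r-2$, and $F(m'+1)-F(m')$ if $t=r-1$. So 3) follows by induction. For 4), we choose $t\in\{0,1\}$ with $m+t\not\equiv -1\pmod r$. Then 2) gives $m+t\equiv t\pmod r$.\fin

\bigskip The next statement is the analogue of [8, Lemma 1.4].

\st{Lemma 2.2.} Suppose that $g(n+s)=g(n'+s)$ for $0\leq s<L$, with $L\geq 1$. If $L\geq 4r^j$ with $j\geq 0$, then $n\equiv n'\pmod{Dr^{j+1}}$. If $n\neq n'$, then $|n-n'|\geq D\max(1,L/4)$.

\st{Proof.} Suppose $L\geq 4r^j$. There exists $s\in\{0,1,2\}$ such that neither $n+s$ nor $n'+s$ is congruent to $-1$ modulo $r$. By 2) of Lemma 2.1, we can write $n=rm+t$ and $n'=rm'+t$ with the same digit $t$. Then we have $g(m+s)=g(m'+s)$ for $0\leq s<L/r$. It follows that $m\equiv m'\pmod{Dr^j}$, by 1) of Lemma 2.1 if $j=0$, and by induction otherwise. This proves the first statement.

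For the second one, we use 1) of Lemma 2.1 if $L<4$, and the largest possible $j$ otherwise.\fin

\st{Definitions.} Let $\cT$ be a finite nonempty set of Wang tiles, and write $\cA=G\times\cT$. The two components of a letter of $\cA$ are its \emph{direction} and its \emph{tile}. A nonempty word on $\cA$ \emph{has direction} $\gamma$ if its first and last letters both have direction $\gamma$.

Let $F_1(n),F_2(n)$ be the coordinates of $F(n)$ on the basis vectors $b_1,b_2$. For each map $\tau:\Z^2\to\cT$, the \emph{folding word} $Z_\tau$ is the infinite word whose letter in position $n$ is
\[
\bigl(g(n),\ \tau(F_1(n),F_2(n))\bigr).
\]
Its \emph{block} of \emph{level} $j$ and \emph{index} $m$ is the occurrence of a factor on the interval $[mr^j,(m+1)r^j[$. For $j\geq 1$, this block is the product of $r$ blocks of level $j-1$, its \emph{children}.

\medskip We have $F(mr^j+n)=F(m)+F(n)$ for $0\leq n<r^j$. So the word carried by this block depends only on $j$ and $F(m)$, and it has direction $g(m)$. In particular, two children of a block carry the same word if their digits have the same value.

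\st{Definition.} A \emph{fold} with direction $\gamma$ is a sequence $(x_0,\dots,x_{r-1})$ of nonempty words on $\cA$ such that each $x_t$ has direction $\gamma+b_t$, and $x_t=x_{t'}$ whenever $v_t=v_{t'}$. Its \emph{product} $x_0\cdots x_{r-1}$ has direction $\gamma$.

\st{Proposition 2.3.} In each occurrence in $Z_\tau$ of the product of a fold, the terms of the fold are the $r$ children of a block.

\st{Proof.} Consider a digit $t$ of lap $1$ and the digit $t'$ of lap $2$ with the same value. Let $n,n'$ be the positions of $x_t$ and $x_{t'}$, and let $L$ be their common length. By 2) of Lemma 2.1, we have $b_{t-1}\neq b_{t'-1}$ and $b_{t+1}\neq b_{t'+1}$ in $G$. Consequently:
\begin{quote}
$(*)$\quad $g(n+s)=g(n'+s)$ holds for $0\leq s<L$, but fails for $s=-1$ and for $s=L$; moreover $g(n)=g(n+L-1)$.
\end{quote}
If $L\geq 4$, then $n\equiv n'\pmod r$ by Lemma 2.2. Now, for any $m,m'$, the equality $g(rm+s)=g(rm'+s)$ holds for all digits $s$ or for none. So $r$ divides $n$, $n'$ and $L$. As $b_0=b_{r-1}=0$, the triple $(n/r,n'/r,L/r)$ also satisfies $(*)$. We repeat this derivation until the length is at most $3$. The last equality in $(*)$ and 1) of Lemma 2.1 then show that the length is $1$. Hence $x_t$ is a block.

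Each term of the fold is therefore equal, as a word, to a block of some level $j$. By Lemma 2.2, its position is a multiple of $r^j$, so it is itself a block.

Let $j$ be the greatest level of a term, and let $I$ be the set of digits whose terms have level $j$. The gap between two successive such terms has a length divisible by $r^j$, and consists of fewer than $r$ terms of length at most $r^{j-1}$. So the gap is empty, and $I$ is an interval. If $I$ contains a digit, it contains all the digits with the same value. Thus $I$ meets laps $0$ and $3$, contains lap $1$, and finally contains all the digits.

So the terms are consecutive blocks of level $j$. The index of the first one is a multiple of $r$ by 4) of Lemma 2.1.\fin

\st{Definitions.} A sequence $(w_0,\dots,w_{r^2-1})$ of nonempty words on $\cA$ is \emph{regular} if there exists an integer $m\geq 0$, called a \emph{witness}, such that each $w_s$ has direction $g(m+s)$, and $w_s=w_{s'}$ whenever $F(m+s)=F(m+s')$.

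A \emph{condition} is a finite set of systems in which the letters of $\cA$ may appear as constants. An infinite word on $\cA$ \emph{satisfies} the condition if it solves one of these systems.

\st{Theorem 2.4.} For fixed $k$, one can compute from $\cT$ a condition $\Theta$ such that:

\noindent 1) if $\tau$ is a tiling of $\Z^2$ by $\cT$, then $Z_\tau$ does not satisfy $\Theta$;

\noindent 2) if some infinite word on $\cA$ does not satisfy $\Theta$, then $\cT$ tiles $\Z^2$.

\st{Proof.} The condition $\Theta$ says that at least one of the following is true:

\noindent a) some factor of length $r^2$, considered as a sequence of one-letter words, is not regular;

\noindent b) some factor $a_0\cdots a_{r-1}$ is the product of a fold of one-letter words, and either the tile of $a_1$ cannot be placed on the right of the tile of $a_0$, or the tile of $a_2$ cannot be placed above it;

\noindent c) there exist $r^2$ folds, any two consecutive ones having a term in common, with products $w_0,\dots,w_{r^2-1}$ such that $w_0\cdots w_{r^2-1}$ is a factor and $(w_0,\dots,w_{r^2-1})$ is not regular.

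This is indeed a condition. Statements a) and b) are finite lists of constant factors. For c), we note that conjunctions and disjunctions of equations can be expanded into a disjunction of systems. A factor $x$ has direction $\gamma$ if and only if it has one of the forms $a$, $aa'$, $aya'$, where $a,a'$ are letters of direction $\gamma$. Two factors are distinct if and only if one is a proper prefix of the other, or they have the forms $paq$ and $pa'q'$ for distinct letters $a,a'$, where each of $p,q,q'$ is a variable or is omitted. Finally, a witness only prescribes a list of $r^2$ directions and a set of equalities. There are finitely many such prescriptions, and they depend only on $k$. So, once the directions of the $w_s$ are given, non-regularity is a conjunction of disjunctions of inequalities.

Now we prove 1). Any $r^2$ consecutive blocks of $Z_\tau$ of the same level form a regular sequence, with the index of the first one as a witness. So a) is false. By Proposition 2.3, a fold of one-letter words is a block of level $1$. The tiles of its first three letters are $\tau(x,y)$, $\tau(x+1,y)$ and $\tau(x,y+1)$ for some $x,y$, so b) is false. In c), each $w_s$ is a block whose children are the terms of its fold. Two such blocks have the same level if their folds have a term in common. So the $w_s$ are consecutive blocks of the same level, and c) is false.

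To prove 2), we consider a word $W$ which does not satisfy $\Theta$. We say that an infinite sequence of words is regular if any $r^2$ consecutive terms form a regular sequence. We construct regular sequences $U^0,U^1,\dots$ such that the terms of $U^j$ have length $r^j$ and their product is a suffix of $W$. As a) is false, we can take for $U^0$ the sequence of letters of $W$.

Suppose that $U^j=(U_n)_{n\geq 0}$ is constructed, and choose a witness $m_n$ for each $(U_n,\dots,U_{n+r^2-1})$. Lemma 2.2 gives $m_{n+1}\equiv m_n+1\pmod r$. After discarding fewer than $r$ terms, we can suppose $m_n\equiv n\pmod r$. Then each $(U_{rn},\dots,U_{rn+r-1})$ is a fold. We define the \emph{derivative} $U^{j+1}$ as the sequence of products of these folds.

Write $m_{rn}=rm$. By 3) of Lemma 2.1, we have $F(m+1)-F(m)=b_{t+1}-b_t$ for some $t\leq r-2$. It follows that $F(rm+t+1)=F(r(m+1)+t)$, and therefore $U_{rn+t+1}=U_{r(n+1)+t}$. So consecutive folds have a term in common. As c) is false, $U^{j+1}$ is regular.

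Now consider a term of $U^{j+2}$. It consists of $r^2$ terms $w_0,\dots,w_{r^2-1}$ of $U^j$, with a witness of the form $rm$. The $r$ terms of $U^{j+1}$ which compose it form a fold, and their directions are $g(rm+rs)=g(m+s)$. So $r$ divides $m$ by 4) of Lemma 2.1. Consequently $F(rm+rs+t)=F(m/r)+b_s+b_t$, and
\[
w_{rs+t}=w_{rt+s}\qquad\text{for any digits } s,t.
\]

Take a term $w$ of $U^j$, and write its positions with $j$ digits in base $r$. By the equality above, applied at all the lower levels, exchanging two adjacent digits of a position does not change the letter of $w$. So that letter is unchanged by any permutation of the digits. For $x,y\geq 0$ with $x+y\leq j$, let $\tau(x,y)$ be the tile at the positions which have $x$ digits $1$, $y$ digits $2$ and $j-x-y$ digits $0$. If $x+y<j$, we can choose such a position with last digit $0$. Then $\tau(x,y)$, $\tau(x+1,y)$ and $\tau(x,y+1)$ are the first three tiles of a fold of one-letter words. They match since b) is false.

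Thus $\cT$ tiles arbitrarily large triangles, and it tiles $\Z^2$ by compactness.\fin

\sect{3. Folding words on $k$ letters and the avoidability index.}

Patterns have no constants, and the alphabet $\cA$ is large. We deal with both difficulties by coding folding words on $k$ letters. We show that the coded words are rigid, and that their letters are the only $k$ words which generate a long factor. Then we prove the results announced.

We write $\Sigma=\{0,\dots,k-1\}$ and $H=(k+1)^2$, and we identify $\cA$ with $\{0,\dots,\beta-1\}$. For each $a\in\cA$, we write
\[
\ell(i,a)=\begin{cases}1+i+2Ha&\text{for } 0\leq i<H,\\ 1+i+2H(\beta-1-a)&\text{for } H\leq i<2H,\end{cases}
\]
\[
\psi(a)=\prod_{i=0}^{2H-1}\ 0^{\ell(i,a)}\,1^{\ell(i,a)}\cdots(k-1)^{\ell(i,a)}.
\]
The term of index $i$ in this product is \emph{round} $i$ of $\psi(a)$. The integer $\ell(i,a)$ determines $i$ and $a$. All the words $\psi(a)$ have the same length $\Lambda$.

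For a word $y$ on $\cA$, we call \emph{code blocks} of $\psi(y)$ the occurrences which are the images of the letters of $y$. A \emph{run} of a word is a maximal occurrence of a power of a letter. We say that a finite word is \emph{long} if it has at least three runs, and \emph{short} otherwise. In Lemma 3.1 and Propositions 3.2 and 3.3, we fix $\tau:\Z^2\to\cT$ and we write $X=\psi(Z_\tau)$.

\st{Lemma 3.1.} 1) Let $\pi$ be a permutation of $\Sigma$. If $\pi(\psi(a))$ occurs in a word $\psi(y)$, then $\pi$ is the identity and the occurrence is a code block.

\noindent 2) Let $w$ be a long factor of $X$. Its occurrences have positions congruent modulo $\Lambda$, so they all contain the same number $L$ of code blocks. If $L\geq 4r^j$, these positions are congruent modulo $\Lambda r^{j+1}$.

\noindent 3) For $\lambda=\max(1,L/4)$, each occurrence of $w$ meets at most $6\lambda$ code blocks, and the positions of two distinct occurrences differ by at least $D\lambda\Lambda$.

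\st{Proof.} Round $1$ of $\pi(\psi(a))$ gives $k$ consecutive runs of $\psi(y)$ with length $\ell(1,a)$. Consecutive rounds of $\psi(y)$ have different run lengths, so these runs form round $1$ of a code block $\psi(a)$. This proves 1).

A run of $w$ which is neither the first one nor the last one is a run of $X$. Its length and its letter determine the word $\psi(a)$ which contains it, and its place in that word. So the positions of $w$ are congruent modulo $\Lambda$. Moreover, two occurrences of $w$ give two occurrences in $Z_\tau$ of the same factor of length $\max(1,L)$. The other statements follow from Lemma 2.2 and from $L+2\leq 6\lambda$.\fin

\st{Proposition 3.2.} The word $X$ is $\Lambda r^2$-rigid.

\st{Proof.} Suppose that a factor $z$ with $|z|\geq 4\Lambda$ has a period $d\leq |z|/2$. Its prefix $w$ of length $|z|-d\geq 2\Lambda$ contains a code block, so it is long. It has two occurrences at distance $d$. Lemma 3.1 gives $d\geq D\lambda\Lambda>6\lambda\Lambda\geq |w|\geq d$, a contradiction. So (R1) is true.

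Now consider $u,v,x,y$ as in (R2), and the least $j\geq 0$ such that $\Lambda r^j\geq\max(|x|,|y|)$. We have $|u|,|v|\geq\Lambda r^{j+1}$, so $u$ and $v$ each contain at least $4r^j$ code blocks. Fix occurrences of $uxv$ and $uyv$. By Lemma 3.1, the two positions of $u$ are congruent modulo $\Lambda r^{j+1}$, and so are the two positions of $v$. It follows that $|x|=|y|$.

Let $K$ be the image under $\psi$ of a block of level $j+1$, and suppose that $K$ meets $x$. Then $K$ lies inside $uxv$. The corresponding part $K'$ of $uyv$ is also the image of a block of level $j+1$. As $x$ meets the images of at most two consecutive children in $K$, it misses lap $0$ or lap $3$. So $K$ and $K'$ agree on one lap. Each lap contains all the values, so $K$ and $K'$ carry the same word. Hence $x=y$.\fin

\st{Proposition 3.3.} Let $\cG$ be a set of at most $k$ nonempty words. If a factor of $X$ is a product of at least $2^{k+1}\Lambda$ terms taken in $\cG$, then $\cG=\Sigma$.

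\st{Proof.} We fix an occurrence of the product. First we show that it contains a code block which only meets short terms.

Suppose that this is false. Any $2\Lambda$ consecutive terms cover a code block, so they include a long term. Thus there are at least $2^k$ long terms. Now any sequence of at least $2^k$ elements with at most $k$ different values has a nonempty segment in which no value appears exactly once. This is proved by induction on $k$, by cutting the sequence at a value which appears once.

Take such a segment in the sequence of long terms. Let $M$ be the number of code blocks which meet the interval that it spans. Each of these code blocks meets a term of the segment. Consider a word $w$ which appears $c\geq 2$ times in the segment. By 3) of Lemma 3.1, we have $M>(c-1)D\lambda\geq cD\lambda/2$, and these $c$ terms meet at most $6c\lambda<12M/D$ code blocks. Summing over $w$ gives $M<12kM/D$, which contradicts $D>12k$.

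So we have a code block $\psi(a)$ which is covered by short terms. Suppose that $\cG$ contains no power of some letter $c$. Then each run of $c$ in $\psi(a)$ consists of the last run of a term, or the first run of a term, or one of each. This allows at most $(k+1)^2$ lengths, whereas these runs have $2H$ different lengths.

Consequently $\cG$ contains a power $c^{n_c}$ of each letter $c$, and it has no other element. Each $n_c$ divides both $\ell(0,a)$ and $\ell(1,a)=\ell(0,a)+1$, so $n_c=1$.\fin

\st{Theorem 3.4.} For each $k\geq 2$, there is an algorithm which associates to each finite nonempty set $\cT$ of Wang tiles a pattern $\Pi$. The index of $\Pi$ is $k$ if $\cT$ tiles $\Z^2$, and $k+1$ otherwise.

\st{Proof.} We use the notation above for $k$ and $\cT$. We also carry out the construction for $k+1$ and a single tile, which gives a word $X^+$ on $k+1$ letters and constants $r^+,\Lambda^+$. We write
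\[
N=\max(2^{k+1}\Lambda,\ 2^{k+2}\Lambda^+),\qquad C=\max(\Lambda r^2,\ \Lambda^+(r^+)^2).
\]
We say that a word of length $N$ on $\Sigma$ is \emph{admissible} if it is a factor of $\psi(y)$ for some word $y$ on $\cA$. An admissible word contains some $\psi(a)$, and therefore all the letters of $\Sigma$.

We take variables $E_0,\dots,E_{k-1}$. For each word $z$ on $\Sigma$, we denote by $\widehat z$ the word obtained by replacing each letter $c$ with $E_c$. We consider two finite families of systems without constants.

\noindent (I) For each word $z$ of length $N$ on $\Sigma$ which is not admissible after any permutation of the letters, we take the system $\widehat z\doteq\widehat z$.

\noindent (II) For each admissible $z$, each system $S$ of the condition $\Theta$ of Theorem 2.4, and each choice of letters $a_x,a'_x\in\cA$ for the variables $x$ of $S$, we take the system which consists of:

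- the equation $\widehat z\doteq\widehat z$;

- the equations of $S$, with each constant $a$ replaced by $\widehat{\psi(a)}$;

- the equations $x\,\widehat{\psi(a'_x)}\doteq\widehat{\psi(a_x)}\,y_x$, where the $y_x$ are new variables.

\noindent Let $\Pi$ be the pattern given by Theorem 1.1 for $C$ and all these systems.

First we show that the index of $\Pi$ is $k$ or $k+1$. In a recurrent word on $k-1$ letters, a factor of length $N$ is not admissible after any permutation of $\Sigma$. So this word solves a system of (I) and encounters $\Pi$. On the other hand, each of our systems requires a factor which is a product of $N$ terms with at most $k$ different values. By Proposition 3.3 applied to $k+1$, the word $X^+$ has no such factor. As $X^+$ is $C$-rigid, it avoids $\Pi$.

Now suppose that $\tau$ is a tiling of $\Z^2$ by $\cT$, and that $X=\psi(Z_\tau)$ encounters $\Pi$. By Proposition 3.2 and Theorem 1.1, $X$ solves one of our systems. By Proposition 3.3, we have $E_c=\pi(c)$ for a permutation $\pi$ of $\Sigma$. So $\pi(z)$ is admissible, and the system belongs to (II). Then $z$ contains some $\psi(a)$, and $\pi$ is the identity by 1) of Lemma 3.1. The same statement, applied to the last equations of (II), shows that the value of each variable $x$ of $S$ is the image under $\psi$ of a nonempty word on $\cA$. Finally, $\psi$ is injective and, again by 1) of Lemma 3.1, $\psi(y)$ is a factor of $X$ only if $y$ is a factor of $Z_\tau$. So $Z_\tau$ solves $S$, contrary to Theorem 2.4. Hence $X$ avoids $\Pi$, and the index is $k$.

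Conversely, suppose that $\Pi$ is $k$-avoidable, and let $Y$ be a recurrent word on $\Sigma$ which avoids it. By Theorem 1.1, $Y$ solves none of our systems. In view of (I), each factor of length $N$ of $Y$ is the image of an admissible word under a permutation. Two such factors at consecutive positions overlap on at least $2\Lambda$ letters. By 1) of Lemma 3.1, they have the same permutation, and their code blocks are aligned. So, after renaming the letters, some suffix of $Y$ is equal to $\psi(W)$ for an infinite word $W$ on $\cA$.

Suppose that $W$ solves a system $S$ of $\Theta$. For each variable $x$ of $S$, let $a_x$ be the first letter of its value, and let $a'_x$ be a letter which follows that value in $W$. We apply $\psi$ to the solution, and we take $E_c=c$ and any factor $z$ of length $N$ of $\psi(W)$. Then $Y$ solves the corresponding system of (II), a contradiction. So $W$ does not satisfy $\Theta$, and $\cT$ tiles $\Z^2$ by Theorem 2.4.\fin

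\st{Corollary 3.5.} Every integer $k\geq 2$ is the index of a pattern. In particular, no finite alphabet suffices to avoid all the avoidable patterns.

\st{Proof.} We apply Theorem 3.4 to one tile whose four edges have the same colour.\fin

\st{Corollary 3.6.} For each $k\geq 2$, no algorithm decides whether a pattern is $k$-avoidable. This remains true for patterns which are known to have index $k$ or $k+1$.

\st{Proof.} By Theorem 3.4, such an algorithm would decide whether a finite set of Wang tiles can tile $\Z^2$, contrary to Berger's theorem.\fin

\st{Remark.} The patterns obtained here are extremely long, since each application of Lemma 1.1.2 introduces equations for all the pairs of flags. We do not know the least number of variables in a pattern of index $6$, nor how fast the greatest finite index grows with the number of variables.

\bigskip\bigskip

\begin{center}
\textbf{References}
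\end{center}

\noindent [1] K.A. Baker, G.F. McNulty, W. Taylor, Growth problems for avoidable words, Theoret. Comput. Sci. 69 (1989), 319-345.

\noindent [2] D.R. Bean, A. Ehrenfeucht, G.F. McNulty, Avoidable patterns in strings of symbols, Pacific J. Math. 85 (1979), 261-294.

\noindent [3] R. Berger, The undecidability of the domino problem, Mem. Amer. Math. Soc. 66 (1966).

\noindent [4] J. Cassaigne, Unavoidable patterns, Chapter 3 in M. Lothaire, Algebraic Combinatorics on Words, Cambridge University Press, 2002.

\noindent [5] R.J. Clark, The existence of a pattern which is 5-avoidable but 4-unavoidable, Internat. J. Algebra Comput. 16 (2006), 351-367.

\noindent [6] J. Currie, Open problems in pattern avoidance, Amer. Math. Monthly 100 (1993), 790-793.

\noindent [7] J. Karhum\"aki, F. Mignosi, W. Plandowski, The expressibility of languages and relations by word equations, J. ACM 47 (2000), 483-505.

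\noindent [8] F. Oger, Paperfolding sequences, paperfolding curves and local isomorphism, arXiv:0806.1210 (2008).

\noindent [9] R.M. Robinson, Undecidability and nonperiodicity for tilings of the plane, Invent. Math. 12 (1971), 177-209.

\noindent [10] A.I. Zimin, Blocking sets of terms, Math. USSR Sbornik 47 (1984), 353-364.

\end{document}
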